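\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amssymb,amsthm,mathtools}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The ten martini problem for trigonometric polynomials]{Spectral curves, Hodge theory, and the ten martini problem for trigonometric polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
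We prove that a one-frequency quasiperiodic Schr\"odinger operator with an arbitrary non-constant trigonometric polynomial potential has Cantor spectrum whenever the frequency has unbounded partial quotients. This explicit set of frequencies has full measure and is the same for all potentials. For a general analytic potential we show that, at these frequencies, the spectrum can contain an interval only if the Lyapunov exponent vanishes there on the whole strip of analyticity. The proof turns an interval of spectrum into a family of hyperelliptic curves over the complex plane, and rules this family out by a semisimplicity theorem for its monodromy. Badly approximable frequencies remain open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ten martini problem asks for a proof that the almost Mathieu operator has Cantor spectrum at every irrational frequency. It was solved by Avila and Jitomirskaya \cite{aj}. The same question makes sense for all operators
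\begin{equation}\label{sch}
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n
\end{equation}
on $\ell^2(\Z)$, where $\alpha$ is irrational and $v$ is a non-constant real analytic function on $\T=\R/\Z$. The spectrum $\Sigma_{v,\alpha}$ does not depend on $x$ and has no isolated points, so the issue is whether it contains an interval. Trigonometric polynomials $v$ are of particular interest. They describe an electron on a square lattice in a magnetic field, with hopping of arbitrary finite range along one axis.

The known answers are phrased in terms of Avila's global theory \cite{avila}. If $v$ is holomorphic in the strip $|\Im x|<h$, let $L(E,\e)$, $|\e|<h$, be the Lyapunov exponent over $x\mapsto x+\alpha$ of $A(E,\cdot+i\e)$, where
$$A(E,x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.$$
The function $\e\mapsto L(E,\e)$ is convex and piecewise affine, with slopes in $2\pi\Z$. Ge, Jitomirskaya and You \cite{gjy1} called an energy \emph{type I} if the slope after the first turning point is $2\pi$. They proved Cantor spectrum for type I operators at all irrational frequencies, first for even trigonometric polynomials \cite{gjy1} and then for analytic potentials \cite{gjy2}. They also raised the question whether the conclusion holds for every analytic $v$.

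Two things have been learned since. There are no intervals in the part of the spectrum where $L(E,0)>0$ \cite{gjy3}. In the other direction, Argentieri and Avila have announced small analytic potentials whose spectra do contain intervals (see the accounts in \cite{gjy3,lxz}). What is left is therefore the zero exponent regime outside type I. Any positive result there has to distinguish trigonometric polynomials from general analytic functions.

\begin{Definition}
An irrational number is of \emph{unbounded type} if its partial quotients are unbounded, that is, if it is not badly approximable.
\end{Definition}

Almost every number is of unbounded type, and so is every Liouville number.

\begin{Theorem}\label{main1}
Let $\alpha$ be of unbounded type. Then $\Sigma_{v,\alpha}$ is a Cantor set for every non-constant real trigonometric polynomial $v$.
\end{Theorem}

There is no condition on the degree, the size or the symmetry of $v$, or on the acceleration. The theorem follows from a statement that is local in the energy and covers all analytic potentials.

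\begin{Theorem}\label{main2}
Let $\alpha$ be of unbounded type, and let $v$ be non-constant, real on $\T$ and holomorphic in $|\Im x|<h$. If $E$ is an interior point of $\Sigma_{v,\alpha}$, then $L(E,\e)=0$ for all $|\e|<h$.
\end{Theorem}

Thus a turning point of any multiplicity, anywhere in the strip, prevents intervals. At these frequencies, examples such as those of Argentieri and Avila are possible only because $v$ stops being analytic before a turning point is reached.

\begin{Remark}
We do not prove the full ten martini statement for trigonometric polynomials. Badly approximable frequencies, such as the golden mean, are not covered. The arithmetic hypothesis is used only in Section \ref{limit}.
\end{Remark}

\begin{Remark}
The new part of Theorem \ref{main2} is the case where $L(\cdot,0)$ vanishes near $E$. For positive exponent we quote \cite{gjy3}.
\end{Remark}

\begin{Remark}
The solution for the almost Mathieu operator built on \cite{cey,puig}. For other analytic potentials, Cantor spectrum was proved for generic small $v$ at Diophantine frequencies \cite{eli}, and at positive exponent for almost every frequency \cite{gs}; see also \cite{hsy}. For the opening of all gaps of type I operators see \cite{lxz,ge}. Outside type I individual gaps can close (see the discussion in \cite{gjy3}), and our proof makes no attempt to open a prescribed gap.
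\end{Remark}

Two ingredients of the proof involve no dynamics. The first concerns families of discriminants. For $w\in\C$, let $y(w)$ be a root of $y+y^{-1}=w$ with $|y|\ge1$.

\begin{Theorem}\label{curves}
Let $\Delta(\rho,Z)=\sum_{l=0}^ka_l(\rho)Z^l$, where $k\ge1$, the $a_l$ are entire and $a_k$ is a non-zero constant. Let $c_0>0$ and $c_1,\dots,c_k\in\R$, and put
$$\Lambda(\eta,t)=\max_{0\le l\le k}(c_l\eta+lt).$$
Assume that for every $\rho$ with $\eta=\Im\rho>0$:
\begin{enumerate}
\item $\log|y(a_0(\rho))|=c_0\eta$;
\item if $\Delta(\rho,\cdot)$ omits $[-2,2]$ on the circle $|Z|=e^t$, then the mean of $\log|y(\Delta(\rho,Z))|$ over this circle is $\Lambda(\eta,t)$.
\end{enumerate}
Then $c_l<c_0$ for all $l\ge1$.
\end{Theorem}

The second is a version of the semisimplicity theorem of Deligne \cite{del} (see also Schmid \cite{schmid}) over a base that need not be algebraic. No growth condition is imposed on the family.

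\begin{Theorem}\label{hodge}
Let $S\subset\C$ be closed and discrete, and let $X_\rho$, $\rho\in\C\setminus S$, be a holomorphic family of compact Riemann surfaces. Let $\gamma\in H_1(X_{\rho_0},\Z)$, and suppose that $\gamma$ has parallel transports of arbitrarily small Hodge norm. Then the real span of the monodromy orbit of $\gamma$ is invariant under the Hodge star in every fiber.
\end{Theorem}

\subsection{Further results and remarks}
Theorem \ref{main2} gives Cantor spectrum on an open set of analytic potentials around every trigonometric polynomial.

\begin{Corollary}\label{cor}
Let $\alpha$ be of unbounded type, and let $v$ be real on $\T$ and holomorphic in $|\Im x|<h$. If
\begin{equation}\label{open}
\min_{x\in\T}|v(x+i\e)|>4+\max_{x\in\T}|v(x)|\quad\text{for some }|\e|<h,
\end{equation}
then $\Sigma_{v,\alpha}$ is a Cantor set. Condition \eqref{open} holds, with $h=\infty$, for every non-constant $v$ whose Fourier coefficients are $O(|n|^{-c|n|})$ for some $c>2$.
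\end{Corollary}

We expect Theorem \ref{main2} to hold for all irrational $\alpha$. For badly approximable $\alpha$ the rescaling limit used below is again an irrational cocycle and has no spectral curve, so another idea is needed.

\subsection{Structure of the rest of the paper}
Section \ref{strategy} outlines the argument, and Section \ref{pre} lists the results we quote. Section \ref{turning} studies the first turning point near an interval of spectrum, and Section \ref{limit} constructs the limiting discriminant. Theorems \ref{hodge} and \ref{curves} are proved in Sections \ref{sechodge} and \ref{seccurves}. The proofs of the main results are completed in Section \ref{final}. The appendix contains an estimate for subharmonic functions.

\section{The strategy}\label{strategy}

Suppose that $L(E,0)=0$ on an interval $I$, and that $L(E,\cdot)$ has a turning point. As in \cite{aj,gjy1}, we start from Kotani theory, which continues the $m$-function across $I$. From there the argument has three steps.

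\emph{Step 1.} The height of the first turning point is a radius of convergence. By Hartogs' argument it satisfies the super-mean value inequality at points of $I$. Suppose that the slope jumps there from $0$ to $2\pi k$. When $E$ leaves the real axis, the turning point may split into several. Near a typical point of $I$, after rescaling, the exponent looks like the function $\Lambda$ of Theorem \ref{curves}, and the inequality says that $c_l\ge c_0$ for some $l\ge1$. For $k=1$ this is already impossible, for every $\alpha$. For $k\ge2$ potential theory allows it.

\emph{Step 2.} If $q_{n+1}/q_n$ is large, the transfer matrix over $q_n$ steps moves the phase very slowly. We show that in a suitable frame its rescaled trace converges to a polynomial $\Delta(\rho,Z)$ with entire coefficients, where $\rho$ is the rescaled energy. This polynomial computes the limit of the Lyapunov exponent, so it satisfies the hypotheses of Theorem \ref{curves}. We use commuting pairs as in the renormalization of \cite{ak}. The appearance of a spectral curve in the adiabatic limit is familiar from the semiclassical theory of Harper's equation \cite{hs,bf}. The point here is to obtain the limit with no bound on the transfer matrices.

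\emph{Step 3.} The curves $y+y^{-1}=\Delta(\rho,Z)$ carry a differential of the third kind, and $c_l/c_0$ is one of its normalized periods. The fact that this period is constant and real propagates under monodromy. By Theorem \ref{hodge} it is then a period of the real-normalized differential (for which see, e.g., \cite{gk}). In other words, it is the part of a unit electric current that crosses a given cycle. Green's identity shows that this part is less than one, which contradicts Step 1.

\section{Preliminaries}\label{pre}

\subsection{Continued fractions}
Let $p_n/q_n$ be the convergents of $\alpha$ and $\delta_n=q_n\alpha-p_n$. The signs of $\delta_n$ alternate, $|\delta_n|<1/q_{n+1}$, and
$$q_n|\delta_{n-1}|+q_{n-1}|\delta_n|=1.$$
If $\alpha$ is of unbounded type, then along a subsequence
\begin{equation}\label{cf}
q_n\delta_n\to0,\qquad q_n|\delta_{n-1}|\to1.
\end{equation}

\subsection{Global theory}
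We use the following facts for irrational $\alpha$ and complex $E$; see \cite{avila,ajs,bj}.
\begin{enumerate}
\item[(G1)] $L(E,\Im x)$ is continuous and plurisubharmonic in $(E,x)$.
\item[(G2)] $L(E,\cdot)$ is convex and piecewise affine with slopes in $2\pi\Z$. It is even if $E$ is real.
\item[(G3)] If $L(E_0,\cdot)$ is positive and affine near $\e_0$, then the cocycle $A(E_0,\cdot+i\e_0)$ is uniformly hyperbolic. Near such a point the stable and unstable lines are holomorphic in $(E,x)$, and $L(E,\e)=\ell(E)+2\pi k\e$ with $\ell$ harmonic and $k\in\Z$.
\item[(G4)] If $E\notin\R$, the cocycle is uniformly hyperbolic at $\e=0$, and $L(E,\cdot)$ has slope zero there. The function $L(E,0)=L(\bar E,0)$ is positive and harmonic off $\R$.
\end{enumerate}

\subsection{Intervals in the spectrum}
Let $\mathbb H$ be the upper half-plane. The first statement below is Kotani's theorem \cite{kot,sim}, in the form used in \cite{aj} and stated in \cite[Theorem 7.1]{gjy1}.

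\begin{Theorem}\label{kotani}
If $L(E,0)=0$ on an open interval $I$, then there is a continuous function $m:(\C\setminus(\R\setminus I))\times\T\to\mathbb H$, holomorphic in $E$, such that
$$m(E,x+\alpha)=E-v(x)-1/m(E,x).$$
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 1.1]{gjy3}}]\label{super}
For non-constant real analytic $v$ and irrational $\alpha$, the set $\Sigma_{v,\alpha}\cap\{E:L(E,0)>0\}$ contains no interval.
\end{Theorem}

\subsection{Function theory}
Kiselman's minimum principle \cite{kis} says that if $u(E,\Im x)$ is plurisubharmonic on the product of a disc and a horizontal strip, then $\inf_\e u(E,\e)$ is subharmonic.

The $\cos\pi\varrho$ theorem \cite[Chapter 3]{boas} says that a non-constant entire function $f$ of order $\varrho<1/2$ satisfies
$$\limsup_{r\to\infty}\frac{\log\min_{|z|=r}|f|}{\log\max_{|z|=r}|f|}\ge\cos\pi\varrho.$$

The next lemma is proved in the appendix.

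\begin{Lemma}\label{sub}
Let $u$ be subharmonic on the disc $|z|<4r$, with $|u|\le Kq$, $q\ge1$. For every $\lambda\ge1$ and all $t\in[-r,r]$ outside a set of measure at most $C(K,r)/\lambda$,
$$u(t+\zeta/q)\le u(t)+\lambda(1+|\zeta|^2)\qquad\text{for all }\zeta\in\C,\ |\zeta|\le qr.$$
\end{Lemma}

\section{The first turning point}\label{turning}

In this section $\alpha$ is any irrational number, $h<\infty$, and $L(E,0)=0$ on an open interval $I$. For $E\in\C$ put
$$r(E)=\sup\{r\in[0,h):L(E,\e)=L(E,0)\text{ for }0\le\e\le r\}.$$
By (G4), $r(E)>0$ for $E\notin\R$.

\begin{Lemma}\label{hartogs}
Let $E_0\in I$, and let $\bar r$ be the mean of $r$ over a closed disc centered at $E_0$ and contained in $\C\setminus(\R\setminus I)$. Then $r(E_0)\ge\bar r$. In particular $r(E_0)>0$.
\end{Lemma}

\begin{proof}
The vectors $(m(E,x),1)$ and $(\overline{m(\bar E,x)},1)$ span two distinct invariant lines. Let $Q(E,x)$ be the projection onto the first along the second. It is continuous in $(E,x)$ and holomorphic in $E$. Hence the functions
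$$Q_n(E)=\int_\T Q(E,x)e^{2\pi inx}dx$$
are holomorphic and uniformly bounded on the disc.

For non-real $E$ the two lines are the stable and unstable ones. By (G3), $Q(E,\cdot)$ extends holomorphically to $0\le\Im x<r(E)$. Therefore
$$\limsup_{n\to+\infty}\frac1n\log\|Q_n(E)\|\le-2\pi r(E).$$
The mean value inequality and Fatou's lemma give
$$\limsup_{n\to+\infty}\frac1n\log\|Q_n(E_0)\|\le-2\pi\bar r.$$
So $Q(E_0,\cdot)$ has a continuous extension to $0\le\Im x<\bar r$ which is holomorphic in the interior. By boundary uniqueness the extension is still an invariant projection of rank one.

Line bundles over an annulus are trivial, so on this strip the cocycle is holomorphically conjugate to a diagonal one. It follows that $L(E_0,\cdot)$ is the absolute value of an affine function on $(0,\bar r)$.

For small $\e\ge0$ the range of $Q$ is still spanned by $(m,1)$ with $m\in\mathbb H$, and the cocycle multiplies this section by $m$. Hence
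$$L(E_0,\e)=\Big|\Re\int_\T\log m(E_0,x+i\e)\,dx\Big|$$
does not depend on $\e$, and so it is zero. The affine function thus vanishes identically.
\end{proof}

We now move the turning point to height zero.

\begin{Proposition}\label{normal}
Suppose that $r(E)<h$ for some $E\in I$. Then there are a disc $D$ centered on $I$, a holomorphic function $g$ on $D$, an integer $k\ge1$ and $\e_0>0$ with the following properties. The exponent $\cL(E,\e)$ of the cocycle $\tilde A(E,x)=A(E,x+g(E))$ satisfies
\begin{equation}\label{max}
\cL(E,\e)=\max_{0\le l\le k}\big(L_l(E)+2\pi l\e\big),\qquad E\in D,\ |\e|\le\e_0,
\end{equation}
where the $L_l$ are continuous and subharmonic, and
\begin{enumerate}
\item $0\le L_l(E)\le C|\Im E|$, $L_k=0$, and $L_0(E)=L(E,0)\ge C^{-1}|\Im E|$;
\item the function $\min_{1\le l\le k}(L_0-L_l)/l$ has non-positive mean over every disc in $D$ centered on the real axis.
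\end{enumerate}
\end{Proposition}

\begin{proof}
Among the $E\in I$ with $r(E)<h$, choose $E_1$ for which the slope of $L(E,\cdot)$ just after $r(E)$ is smallest. Call this slope $2\pi k$. Take $\e_0>0$ such that $r(E_1)>2\e_0$ and $L(E_1,\cdot)$ is defined and affine on $[r(E_1),r(E_1)+2\e_0]$.

By (G3), $L(E,\e)=\ell(E)+2\pi k\e$ for $(E,\e)$ near $(E_1,r(E_1)+\e_0)$. On a small disc $D$ centered at $E_1$, let $g$ be holomorphic with $\Im g=-\ell/(2\pi k)$. Then $\cL(E,\e)=2\pi k\e$ for $\e$ near $\e_0$.

Let $E\in D$ be real. The slope just after $r(E)$ is at most $2\pi k$ by convexity, and at least $2\pi k$ by the choice of $E_1$. Hence $r(E)=\Im g(E)$ and $\cL(E,\e)=\max(0,2\pi k\e)$.

For every $E\in D$ we have $r(E)>\Im g(E)-\e_0$, once $D$ is small. Otherwise (G2) would give $\cL(E,0)\ge2\pi\e_0$, while $\cL$ is continuous and $\cL(E_1,0)=0$.

So the slopes of $\cL(E,\cdot)$ on $[-\e_0,\e_0]$ increase from $0$ to $2\pi k$. Then \eqref{max} holds with
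$$L_l(E)=\min_{|\e|\le\e_0}\big(\cL(E,\e)-2\pi l\e\big),$$
and $L_0=L(\cdot,0)$, $L_k=0$. These functions are subharmonic by Kiselman's principle. They are non-negative because $\cL\ge\max(0,2\pi k\e)$, and they vanish on $D\cap\R$. After shrinking $D$, the upper bound in (1) follows from the maximum principle on half-discs. The lower bound follows from (G4) and Hopf's lemma.

Finally, the function in (2) equals $2\pi(r-\Im g)$. It vanishes on the real axis and $\Im g$ is harmonic, so (2) is Lemma \ref{hartogs}.
\end{proof}

\section{The adiabatic limit}\label{limit}

\begin{Proposition}\label{exist}
In the setting of Proposition \ref{normal}, let $\alpha$ be of unbounded type. Then there are $\Delta$ and $c_0,\dots,c_k$ which satisfy the hypotheses of Theorem \ref{curves}, and such that $c_l\ge c_0$ for some $l\ge1$.
\end{Proposition}

The proof occupies this section. We work along the subsequence \eqref{cf}, and pass to further subsequences freely. Write
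$$q=q_n,\qquad q'=q_{n-1},\qquad \hbar=q\delta_n,\qquad \theta=q\delta_{n-1}.$$
We assume that $\hbar>0$, so that $\hbar\to0$ and $\theta\to-1$. The case $\hbar<0$ is the same, with horizontal lines traversed in the opposite direction.

\subsection{Choice of base points}
Let $\tilde A_a$ be the iterates of $\tilde A$. The row vector $e_a=(1,0)\tilde A_a(E,x)$ gives the value at site $a$ of a solution in terms of its initial data. Let $W_{a,b}$ be the determinant with rows $e_a,e_b$. Then $|W_{a,a+1}|=1$, and
\begin{gather}
W_{a+l,b+l}(E,x)=W_{a,b}(E,x+l\alpha),\label{cov}\\
W_{a,c}W_{b,e}=W_{a,b}W_{c,e}+W_{a,e}W_{b,c}.\label{plucker}
\end{gather}
Put $B_J=[Jq,(J+1)q)\cap\Z$ and
$$\Phi_J(E,x)=\log\max\{|W_{a,b}(E,x)|:a\in B_0,\ b\in B_J\},\qquad J=0,1,2.$$
These functions are plurisubharmonic, and $-1\le\Phi_J\le Cq$ on a fixed complex neighborhood of $I'\times\T$, where $I'\subset D\cap\R$ is a compact interval. The lower bound comes from \eqref{plucker} applied to the indices $a,a+1,b,b+1$. Let $\mu$ be the sum of the Riesz measures of the $L_l$, restricted to a compact neighborhood of $I'$.

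\begin{Lemma}\label{base}
There are $(E_q,x_q)\in I'\times\T$ and $C,c>0$ such that
\begin{equation}\label{growth}
\Phi_J(E_q+\rho/q,\,x_q+\zeta/q)\le\Phi_J(E_q,x_q)+CR^3
\end{equation}
for $J=0,1,2$, $1\le R\le cq$ and $|\rho|,|\zeta|\le R$. Moreover, for every $R$,
\begin{equation}\label{offaxis}
q\,\mu\big(\{E\notin\R:|E-E_q|<R/q\}\big)\to0.
\end{equation}
\end{Lemma}

\begin{proof}
For each real $E$, apply Lemma \ref{sub} to $\Phi_J(E,\cdot)$ with parameter $\lambda$. For each real $x$ and each dyadic $R\le cq$, apply it with parameter $\lambda R$ to the subharmonic function
$$E\mapsto\sup_{|\zeta|\le R}\Phi_J(E,x+\zeta/q).$$
Together these give \eqref{growth} at all points of $I'\times\T$ outside a set of measure $O(1/\lambda)$. Fix $\lambda$ so that this set has less than half of the total measure.

The integral over $E_q\in I'$ of the quantity in \eqref{offaxis} is at most $2R\,\mu(\{0<|\Im E|<R/q\})$. This tends to zero, even if $R\to\infty$ slowly enough. Chebyshev's inequality finishes the proof.
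\end{proof}

From now on $E=E_q+\rho/q$, $x=x_q+\zeta/q$ and $\eta=\Im\rho$. The subharmonic functions $qL_l(E)$ of $\rho$ lie between $0$ and $C|\eta|$. Along a subsequence they converge in $L^1_{\rm loc}$ and almost everywhere. By \eqref{offaxis} the limits are harmonic off the real axis, so they equal $c_l^\pm|\eta|$ for $\pm\eta>0$.

We have $c_k^\pm=0$ and $c_0^+=c_0^-=:c_0>0$. Property (2) of Proposition \ref{normal} passes to the limit, and gives
$$\min_{l\ge1}\frac{c_0-c_l^+}{l}+\min_{l\ge1}\frac{c_0-c_l^-}{l}\le0.$$
Replacing $\rho$ by $-\rho$ if necessary, and writing $c_l=c_l^+$, we obtain
\begin{equation}\label{bad}
c_l\ge c_0\quad\text{for some }l\ge1.
\end{equation}
For almost every $\rho\in\mathbb H$ and every $t\in\R$,
\begin{equation}\label{Lam}
q\,\cL\Big(E,\frac{t}{2\pi q}\Big)\to\Lambda(\eta,t).
\end{equation}

\subsection{The frame and the commuting pair}
We regard all functions as functions of $(\rho,\zeta)$, and call a sequence \emph{bounded} if it is bounded on each compact subset of $\C^2$. Let
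$$w=\max(\Phi_0,\Phi_1)(0,0),\qquad\kappa=\max\big(0,\Phi_2(0,0)-w\big).$$
We may assume that either $\kappa\to\infty$ or $\kappa$ is bounded. In the second case we reset $\kappa=0$. By \eqref{cov}, a shift of both indices by $q$ is a shift of $\zeta$ by $\hbar$. So \eqref{growth} shows that
\begin{equation}\label{Wb}
e^{-w}W_{a,b}\ \ (0\le a,b<2q)\quad\text{and}\quad e^{-w-\kappa}W_{a,b}\ \ (0\le a,b<3q)
\end{equation}
are bounded, uniformly in $a$ and $b$.

Choose $a_*,b_*\in[0,2q)$ with $|W_{a_*,b_*}(0,0)|=e^w$. Let $G$ be the matrix with rows $e_{a_*},e_{b_*}$, and let $d_q=W_{a_*,b_*}/W_{a_*,b_*}(0,0)$. Define
$$N_q(x)=G(x+q\alpha)\tilde A_q(x)G(x)^{-1},\qquad P_q(x)=G(x+q'\alpha)\tilde A_{q'}(x)G(x)^{-1}.$$
In the variable $\zeta$, the matrices $N_q$ and $P_q$ act over the translations by $\hbar$ and by $\theta$. They satisfy
\begin{gather}
P_q(\zeta+\hbar)N_q(\zeta)=N_q(\zeta+\theta)P_q(\zeta),\label{comm}\\
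\det N_q=\frac{d_q(\zeta+\hbar)}{d_q(\zeta)},\qquad\det P_q=\frac{d_q(\zeta+\theta)}{d_q(\zeta)}.\label{dets}
\end{gather}
Write $N_q^{(J)}(\zeta)=N_q(\zeta+(J-1)\hbar)\cdots N_q(\zeta)$. Its rows are the coordinates of $e_{a_*+Jq}$ and $e_{b_*+Jq}$ in the basis $e_{a_*},e_{b_*}$. By Cramer's rule, $d_qN_q^{(J)}$ is holomorphic. In the same way, \eqref{Wb} shows that $e^{-\kappa}d_qN_q$ and $e^{-\kappa}d_qP_q$ are holomorphic and bounded.

Passing to a subsequence, $d_q$ converges to an entire function $d$ with $d(0,0)=1$, and
$$e^{-\kappa}N_q\to N,\qquad e^{-\kappa}P_q\to P$$
locally uniformly off $\{d=0\}$. The functions $dN$ and $dP$ are entire. By \eqref{growth}, $d$ and $dN$ have order at most $3$.

\subsection{The adiabatic formula}

\begin{Lemma}\label{adiab}
Fix $\rho\in\C$ and $s\in\R$ such that $d(\rho,\cdot)$ has no zeros on the segment $\mathcal I=[-3,3]+is$.
\begin{enumerate}
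\item If $\kappa=0$, then $\limsup q\cL(E,s/q)$ is at most the logarithm of the largest spectral radius of $N$ on $\mathcal I$.
\item If the eigenvalues $y,y'$ of $N$ satisfy $|y|>|y'|$ on $\mathcal I$, then
$$q\cL(E,s/q)=(1+o(1))\kappa+\int_1^2\log|y(\xi+is)|\,d\xi+o(1).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
On $\mathcal I$ we have $\|P_q^{\pm1}\|\le Ce^\kappa$, as long as both the point and its image lie in $\mathcal I$. Follow an orbit that starts in $(0,1)+is$. Apply $N_q$ until $\Re\zeta\ge2$, then apply $P_q$ once, and repeat. Every cycle after the first consists of $(1+o(1))/\hbar$ applications of $N_q$, which carry $\Re\zeta$ from $1+o(1)$ to $2+o(1)$, and one application of $P_q$. It corresponds to $(1+o(1))q/\hbar$ steps of $\tilde A$. For fixed $q$ the matrices $G^{\pm1}$ are bounded on $\mathcal I$, so for almost every starting point these products determine $\cL(E,s/q)$.

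For fixed $J$ we have $N_q^{(J)}\to N^J$ uniformly when $\kappa=0$. Grouping the factors in blocks of length $J$, and then letting $J\to\infty$, gives (1).

For (2), use a continuous basis of eigenvectors of $N$ along $\mathcal I$. In this basis $e^{-\kappa}N_q={\rm diag}(y,y')+o(1)$. So $N_q$ preserves the cones $\{|v_2|\le|v_1|\}$ and $\{|v_2|\le|v_1|/2\}$, and on them it multiplies $v_1$ by $e^\kappa(y+o(1))$. This factor has modulus at least $e^{c(1+\kappa)}$, since $\det N=1$ if $\kappa=0$.

We claim that $P_q$ maps the vectors that reach it back into the larger cone. Let $J=\lfloor1/(2\hbar)\rfloor$, and let $v$ be a unit vector in that cone at the point $\zeta$ which lies $J$ steps before the application of $P_q$. Put $M=N_q^{(J)}(\zeta+\theta)$ and $v'=P_q(\zeta)v$. By \eqref{comm},
$$P_q(\zeta+J\hbar)N_q^{(J)}(\zeta)v=Mv'.$$
With $v_0=(1,0)$, we therefore have
$$\|Mv'\|\,\|Mv_0\|\ge C^{-1}e^{2cJ(1+\kappa)-\kappa}.$$
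On the other hand $|\det(Mv',Mv_0)|\le Ce^\kappa$, by \eqref{dets}. So the angle between $Mv'$ and $Mv_0$ tends to zero. As $Mv_0$ lies in the smaller cone, the claim follows.

A vector that starts in the cone thus stays there forever. In each cycle the logarithm of its norm grows by
$$\frac{1+o(1)}{\hbar}\Big(\kappa+\int_1^2\log|y|\,d\xi+o(1)\Big)+O(1+\kappa).$$
Its growth rate is positive, so it is the Lyapunov exponent. This proves (2).
\end{proof}

\subsection{The a priori bound}

\begin{Lemma}
The case $\kappa\to\infty$ does not occur.
\end{Lemma}

\begin{proof}
Suppose that it does. Then $\det N=0$. We first show that $\tr N(0,0)\ne0$. In this part of the proof everything is evaluated at $(0,0)$ unless an argument $\zeta$ is shown.

Choose $a\in B_0$ and $c\in B_2$ with $|W_{a,c}|=e^{w+\kappa}$, and put $b=a+q$, $e=c+q$. By \eqref{Wb} and Cauchy's estimate,
$$|W_{b,e}|=|W_{a,c}(\hbar)|\ge\tfrac12e^{w+\kappa}.$$
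Each of $W_{a,b}$, $W_{c,e}$, $W_{b,c}$ involves two adjacent blocks, so it is $O(e^w)$. Now \eqref{plucker} gives $|W_{a,e}|\ge C^{-1}e^{w+2\kappa}$.

For $0\le l<2q$ write $e_l=r_lG$. By \eqref{Wb} the rows $r_l$ are bounded near $(0,0)$. We have $e_e=r_{e-2q}(2\hbar)N_q^{(2)}G$, so $|W_{a,e}|\le Ce^w\|N_q^{(2)}\|$. Hence $\|N_q^{(2)}\|\ge C^{-1}e^{2\kappa}$, and $N(0,0)^2\ne0$. Since $\det N=0$, this means that $\tr N(0,0)\ne0$.

Take $\rho=0$, and $s\in(0,1)$ such that $d$ and $\tr N$ have no zeros on $\mathcal I$. Lemma \ref{adiab}(2) gives $q\cL(E_q,s/q)\to\infty$. But $E_q$ is real, so $q\cL(E_q,s/q)=2\pi ks$.
\end{proof}

\subsection{Proof of Proposition \ref{exist}}
We now have $\kappa=0$ and $\det N=1$. Put $\Delta=\tr N$.

By \eqref{comm} and \eqref{dets}, $PN=N(\cdot-1)P$ and $\det P\not\equiv0$. So $\Delta$ is $1$-periodic in $\zeta$.

For each $J$, the holomorphic functions $d_qN_q^{(J)}$ converge off $\{d=0\}$, and hence everywhere by the maximum principle. Thus $d\,\tr N^J$ is entire for all $J$. Since $\tr N^J$ is a monic polynomial of degree $J$ in $\Delta$, the function $\Delta$ can have no poles. We may therefore write
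$$\Delta=\sum_{l\in\Z}a_l(\rho)Z^l,\qquad Z=e^{-2\pi i\zeta},$$
with entire coefficients. Note that $|Z|=e^t$ corresponds to $\Im\zeta=t/2\pi$.

Fix $\rho\in\mathbb H$ such that \eqref{Lam} holds and $d(\rho,\cdot)\not\equiv0$. This excludes a set of measure zero. Lemma \ref{adiab} applies for all but countably many $t$, and continuity covers the remaining values. We obtain hypothesis (2) of Theorem \ref{curves} for this $\rho$, and also
\begin{equation}\label{upper}
\Lambda(\eta,t)\le\max_{|Z|=e^t}\log|y(\Delta(\rho,Z))|.
\end{equation}

As an entire quotient of functions of order at most $3$, $\Delta$ has finite order in $\zeta$. So the two halves of its Laurent series have order zero, in $Z$ and in $1/Z$ respectively. Recall that $\Lambda=c_0\eta$ for $t\ll0$, and $\Lambda=kt$ for $t\gg0$.

If the negative half were non-zero, the $\cos\pi\varrho$ theorem would give circles with $t\to-\infty$ and $\min|\Delta|\to\infty$, contradicting (2). If the positive half were transcendental, it would give circles with $t\to+\infty$ and $t^{-1}\log\min|\Delta|\to\infty$, again contradicting (2). So $\Delta(\rho,\cdot)$ is a polynomial. It is non-constant by \eqref{upper}. Letting $t\to+\infty$ in (2) shows that its degree is $k$ and that $|a_k(\rho)|=1$. Letting $t\to-\infty$ in \eqref{upper} shows that $a_0(\rho)\notin[-2,2]$, and then (2) gives $\log|y(a_0(\rho))|=c_0\eta$.

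All this holds for almost every $\rho\in\mathbb H$. Hence $a_l\equiv0$ for $l<0$ and for $l>k$, the coefficient $a_k$ is constant, and (1), (2) hold throughout $\mathbb H$ by continuity. Together with \eqref{bad}, this proves the proposition.\qed

\section{Monodromy over the plane. Proof of Theorem \ref{hodge}}\label{sechodge}

Put $B=\C\setminus S$. The only property of $B$ that we use is the following.
\begin{equation}\label{liou}
\text{A subharmonic function on $B$ that is bounded above is constant.}
\end{equation}
Indeed, such a function extends across $S$, and Liouville's theorem applies.

On the universal cover $\tilde B$, identify all the spaces $H_1(X_\rho,\R)$ with one space $V$, with intersection form $\Omega$. The Hodge star is a complex structure $J_\rho$ on $V$, and the Hodge norm is $\|u\|_\rho^2=\Omega(u,J_\rho u)$. A real symplectic basis $A_l,B_l$ of $V$ determines a symmetric period matrix $\tau=X+iY$, which is holomorphic in $\rho$ and has $Y>0$. The Gram matrix of the $A_l$ in the Hodge norm is $Y^{-1}$, and
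\begin{equation}\label{star}
J_\rho A_l=\sum_m(Y^{-1})_{ml}B_m-\sum_m(XY^{-1})_{ml}A_m.
\end{equation}

Let $\mathcal U$ be the space of those $u\in V$ for which $J_\rho u$ does not depend on $\rho$. It is invariant under monodromy and under every $J_\rho$. So its $\Omega$-complement $\mathcal U^\perp$ is also its orthogonal complement in every Hodge norm. Vectors of $\mathcal U$ have constant norm. Since $\inf_\rho\|\gamma\|_\rho=0$, we get $\gamma\in\mathcal U^\perp$. If $M$ denotes the span of the monodromy orbit of $\gamma$, then
\begin{equation}\label{MU}
M\subset\mathcal U^\perp.
\end{equation}

\subsection{The space $M$ is symplectic}
The space $M_0=M\cap M^\perp$ is rational, isotropic and invariant under monodromy. Suppose that it has dimension $p>0$. Choose a symplectic basis in which $A_1,\dots,A_p$ generate the integer points of $M_0$. Let $F$ consist of the first $p$ columns of the identity matrix, and let $\Gamma=F^TY^{-1}F$ be the Gram matrix of $A_1,\dots,A_p$.

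Monodromy acts on $M_0$ with determinant $\pm1$. So $\varphi=(\det\Gamma)^{-1/p}$ is a positive function on $B$. Put $\xi_\rho=Y^{-1}F\Gamma^{-1}$. Every real matrix $\xi$ with $F^T\xi=I$ satisfies
\begin{equation}\label{schur}
\xi^TY\xi=\Gamma^{-1}+(\xi-\xi_\rho)^TY(\xi-\xi_\rho).
\end{equation}
Fix $\rho_1$, and take $\xi=\xi_{\rho_1}$ and $K(\rho)=\xi^TY(\rho)\xi$. Then
\begin{equation}\label{amgm}
\varphi(\rho)\le(\det K(\rho))^{1/p}\le\frac{\varphi(\rho_1)}{p}\tr\big(K(\rho_1)^{-1}K(\rho)\big),
\end{equation}
with equality at $\rho_1$. The right side is harmonic on $\tilde B$. Since $\rho_1$ is arbitrary, $\varphi$ is superharmonic, and by \eqref{liou} it is constant.

The right side of \eqref{amgm} now attains its minimum at $\rho_1$. So it is constant, and both inequalities are equalities everywhere. The second equality gives $K(\rho)=K(\rho_1)$. The first, with \eqref{schur}, gives $\Gamma^{-1}=K$ and $\xi_\rho=\xi$.

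Hence $Y^{-1}F=\xi\Gamma$ is constant. The holomorphic matrix $\tau Y^{-1}F$ then has constant imaginary part $F$, so its real part $XY^{-1}F$ is constant too. By \eqref{star}, $M_0\subset\mathcal U$. This contradicts \eqref{MU}. Therefore $V=M\oplus M^\perp$.

\subsection{The splitting is preserved by the Hodge star}
We may assume that both summands are non-zero. Call a symplectic basis \emph{adapted} if it is a union of symplectic bases of $M$ and $M^\perp$. Monodromy permutes the adapted bases. In such a basis consider the point of the Siegel disc
$$\Xi=(\tau-i)(\tau+i)^{-1}=\begin{pmatrix}\Xi_{11}&\Xi_{12}\\ \Xi_{12}^T&\Xi_{22}\end{pmatrix},\qquad\|\Xi\|<1.$$
In constant coordinates on $V\otimes\C$ that respect the splitting, the $(-i)$-eigenspace of $J_\rho$ is the graph of $\Xi(\rho)$. So we must show that $\Xi_{12}=0$.

Let $\chi(\rho)$ be the supremum of $\|\Xi_{12}(\rho)\|$ over all adapted bases. It is a continuous subharmonic function on $B$, bounded by $1$. By \eqref{liou} it is a constant $\chi$. Suppose that $\chi>0$.

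Fix $\rho_1$. There is an adapted basis in which $\Xi_{11}(\rho_1)=\Xi_{22}(\rho_1)=0$. To see this, note that the involution which changes the sign of $\Xi_{12}$ is an isometry of the Siegel disc. It fixes the midpoint of the geodesic from $\Xi(\rho_1)$ to its image, so this midpoint is block diagonal. An adapted change of basis moves the midpoint to $0$. The image of $\Xi(\rho_1)$ is then $-\Xi(\rho_1)$, which is what we claimed.

The off-diagonal block in any other adapted basis is a holomorphic function of $\Xi$, bounded by $1$ and vanishing at $\Xi=0$. By Schwarz's lemma, its norm at $\rho_1$ is at most $\|\Xi(\rho_1)\|=\|\Xi_{12}(\rho_1)\|$. Thus $\|\Xi_{12}(\rho_1)\|=\chi$.

Choose unit vectors $u,u'$ with $u^T\Xi_{12}(\rho_1)u'=\chi$. The holomorphic function $u^T\Xi_{12}(\rho)u'$ has maximal modulus at $\rho_1$, so it equals $\chi$ on $\tilde B$. Since $\|\Xi_{12}\|\le\chi$, it follows that for all $\rho$
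$$\Xi_{12}u'=\chi\bar u,\qquad\Xi_{12}^Tu=\chi\bar u'.$$

At every $\rho$, our basis therefore maximizes $|u^T\Xi_{12}u'|$ among adapted bases. We use the variation $\dot\Xi=K-\Xi\bar K\Xi$ with $K={\rm diag}(K_1,0)$, where $K_1$ is an arbitrary complex symmetric matrix. It changes $u^T\Xi_{12}u'$ at the rate $-\chi(\Xi_{11}u)^T\bar K_1\bar u$. The real part of this must vanish for all $K_1$, so $\Xi_{11}u=0$.

Hence $\Xi(\rho)$ maps $(u,0)$ to $(0,\chi\bar u')$ for all $\rho$. This gives a constant vector in the $(-i)$-eigenspace of every $J_\rho$, with non-zero component in $M\otimes\C$. Its real and imaginary parts lie in $\mathcal U$. But $\mathcal U\subset M^\perp$ by \eqref{MU}, a contradiction. So $\chi=0$.\qed

\section{Spectral curves. Proof of Theorem \ref{curves}}\label{seccurves}

Suppose that $c_l\ge c_0$ for some $l\ge1$. Let $j$ be the largest index at which $(c_0-c_l)/l$, $l\ge1$, is minimal. Then $c_j\ge c_0$. Taking $\sigma$ slightly larger than this minimum and $\nu>0$ small, we have
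\begin{equation}\label{sector}
\Lambda(\eta,t)=c_j\eta+jt\ \text{ for }|t-\sigma\eta|\le3\nu\eta,\qquad c_j+j\sigma>c_0.
\end{equation}
Put $\beta=c_j/c_0\ge1$. All constants below are independent of $\rho$.

\subsection{A long annulus}
Let $\eta$ be large, and let $Z_1,\dots,Z_k$ be the roots of $\Delta(\rho,\cdot)$. The mean of $\log|\Delta|$ over $|Z|=e^t$ is
$$\mathcal J(t)=\log|a_k|+\sum_l\max(t,\log|Z_l|),$$
and $\mathcal J(t)\ge\log|a_0|\ge c_0\eta-1$ by hypothesis (1).

If $t$ is at distance at least $1$ from all $\log|Z_l|$, then $\log|\Delta|=\mathcal J(t)+O(1)$ on the circle. So $\Delta$ omits $[-2,2]$ there, and hypothesis (2) gives $\mathcal J(t)=\Lambda(\eta,t)+O(1)$. Every $t$ is within $2k$ of such a value, and both functions are $k$-Lipschitz. Hence $\mathcal J=\Lambda+O(1)$ everywhere.

The function $\mathcal J$ is convex and has integer slopes. By \eqref{sector}, its slope is $j$ for $|t-\sigma\eta|\le2\nu\eta$ once $\eta\ge\eta_0$. Consequently, on the annulus
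$$\mathcal A_\rho=\{Z:\ |\log|Z|-\sigma\eta|<\nu\eta\}$$
the function $\Delta$ is large. So $y=y(\Delta)$ is holomorphic there, it has winding number $j$, and $\log|y|-j\log|Z|$ has bounded oscillation.

\subsection{The family and its differential}
By hypothesis (1), $y(a_0(\rho))=e^{-i(c_0\rho-b)}$ on $\mathbb H$ for some real $b$. Thus $a_0(\rho)=2\cos(c_0\rho-b)$ on $\C$.

The polynomial $\Delta^2-4$ has entire coefficients and constant leading coefficient. So there is a closed discrete set $S$, off which its roots have locally constant multiplicities and depend holomorphically on $\rho$. We include in $S$ the points where $a_0=\pm2$.

For $\rho\notin S$, let $X_\rho$ be the compact Riemann surface of
$$y+y^{-1}=\Delta(\rho,Z).$$
It is connected, because $\Delta^2-4$ is not the square of a polynomial. These surfaces form a holomorphic family over $\C\setminus S$. Each has the involution $\iota(Z,y)=(Z,1/y)$, and two points $P_\pm$ over $Z=0$, where $y=e^{\mp i(c_0\rho-b)}$. Consider
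$$\omega=\frac{i}{c_0}\,\partial_\rho\log y\,\frac{dZ}{Z}=\frac{i}{c_0}\,\frac{\partial_\rho\Delta}{y-y^{-1}}\,\frac{dZ}{Z}.$$
At a root of $\Delta^2-4$ of multiplicity $p$, the polynomial $\partial_\rho\Delta$ vanishes to order at least $p-1$. So $\omega$ is holomorphic above this root. It is holomorphic above $Z=\infty$, because $\deg\partial_\rho\Delta<k$. Its only poles are $P_\pm$. They are simple, with residues $\pm1$.

For $\eta>\eta_0$, let $\gamma$ be the lift of the positively oriented circle $|Z|=e^{\sigma\eta}$ to the sheet $|y|>1$. The function
$$\Pi(\rho)=\frac1{2\pi i}\oint_\gamma\log\frac{y}{Z^j}\,\frac{dZ}{Z}$$
is locally holomorphic. By hypothesis (2) and \eqref{sector}, its real part is $c_j\eta$. Hence $\Pi'=-ic_j$, and
\begin{equation}\label{period}
\oint_\gamma\omega=2\pi i\beta.
\end{equation}

Let $\omega_0$ be the real-normalized differential. It is the unique differential with simple poles of residues $\pm1$ at $P_\pm$, no other poles, and purely imaginary periods.

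\begin{Lemma}\label{same}
For $\eta>\eta_0$ and $\rho\notin S$, we have $\oint_\gamma\omega_0=2\pi i\beta$.
\end{Lemma}

\begin{proof}
The residues of $\omega$ are real, so $\Re\oint_\gamma\omega$ depends only on the class of $\gamma$ in $H_1(X_\rho,\Z)$. Under parallel transport of $\gamma$ it is a harmonic function on the universal cover of $\C\setminus S$. By \eqref{period} it vanishes on an open set, and so it vanishes identically. Therefore the real part of the holomorphic form $\vartheta=\omega-\omega_0$ has zero periods on the span $M$ of the monodromy orbit of $\gamma$.

The class of $\gamma$ is parallel over $\{\eta>\eta_0\}\setminus S$. It is the core of an embedded annulus whose modulus is proportional to $\eta$, so its Hodge norm tends to zero as $\eta\to\infty$. By Theorem \ref{hodge}, $M$ is invariant under the Hodge star. Hence $\Im\vartheta=*\Re\vartheta$ has zero periods on $M$ as well, and $\oint_\gamma\vartheta=0$.
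\end{proof}

\subsection{The current through $\gamma$}
Write $\Re\omega_0=dU$. The function $U$ is harmonic off $P_\pm$, and $U=\pm\log|Z|+O(1)$ near $P_\pm$. By uniqueness $\iota^*\omega_0=-\omega_0$, so we can normalize $U$ by $U\circ\iota=-U$. Let $G=\log|y|$. It is also odd under $\iota$, it is harmonic above $Z\ne\infty$, and $G(P_\pm)=\pm c_0\eta$.

The gradients of $U$ and $G$ on $\gamma$, taken in the coordinate $\log Z$, are bounded. For $G$ this follows from the bounded oscillation of $G-j\log|Z|$ on $\mathcal A_\rho$. For $U$, Stokes' theorem shows that $\int|{*dU}|=2\pi$ over each regular level set. Let $f$ be a primitive of $\omega_0$ on the unit disc around a point $p\in\gamma$. By Bloch's theorem, $f$ maps some subdomain conformally onto a disc of radius $|f'(p)|/3$. Vertical chords of this disc pull back to arcs of level sets of $U$, and their lengths equal the integrals of $|{*dU}|$ over these arcs. So $|f'(p)|\le3\pi$.

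Let $\bar U$ and $\bar G=(c_j+j\sigma)\eta$ be the means of $U$ and $G$ over $\gamma$. We have $\oint_\gamma*dG=2\pi j$, and $\oint_\gamma*dU=2\pi\beta$ by Lemma \ref{same}.

The curves $\gamma$ and $\iota\gamma$ cut $X_\rho$ into an inner part, which lies above $|Z|<e^{\sigma\eta}$, and an outer part. Green's identity on the inner part gives
$$2\oint_\gamma(U\,{*dG}-G\,{*dU})=-2\pi\big(G(P_+)-G(P_-)\big)=-4\pi c_0\eta.$$
Hence
$$j\bar U=\beta\bar G-c_0\eta+O(1)\ge(c_j+j\sigma-c_0)\eta-O(1),$$
and $\bar U\to+\infty$ as $\eta\to\infty$, by \eqref{sector}. On the outer part $U$ is harmonic, so its Dirichlet integral there is
$$-2\oint_\gamma U\,{*dU}=-4\pi\beta\bar U+O(1).$$
This is negative for large $\eta$, which is impossible. Theorem \ref{curves} is proved.\qed

\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{final}

\begin{proof}[Proof of Theorem \ref{main2}]
It is enough to consider finite $h$. Let $I\subset\Sigma_{v,\alpha}$ be an open interval. By Theorem \ref{super} and continuity, $L(E,0)=0$ on $I$. If $r(E)<h$ for some $E\in I$, then Propositions \ref{normal} and \ref{exist} produce a polynomial $\Delta$ that contradicts Theorem \ref{curves}. So $r(E)=h$ on $I$. Since $L(E,\cdot)$ is even, it vanishes on $(-h,h)$.
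\end{proof}

\begin{proof}[Proof of Corollary \ref{cor} and Theorem \ref{main1}]
For $E\in\Sigma_{v,\alpha}$ we have $|E|\le2+\max_\T|v|$. So \eqref{open} gives $|E-v(x+i\e)|\ge2+\delta$ for some $\delta>0$ and all $x\in\T$. Then $A(E,\cdot+i\e)$ preserves the cone $|u_0|\ge|u_{-1}|$ and multiplies $|u_0|$ by at least $1+\delta$. Hence $L(E,\e)>0$. By Theorem \ref{main2} the spectrum has empty interior. It is compact and has no isolated points, so it is a Cantor set.

Now let $v$ be non-constant, with Fourier coefficients $O(|n|^{-c|n|})$, $c>2$. Write $v=v_+(z)+v_-(1/z)$, where $z=e^{-2\pi ix}$ and $v_-(0)=0$. Since $v$ is real on $\T$, the entire function $v_+$ is non-constant, and its order is at most $1/c<1/2$. By the $\cos\pi\varrho$ theorem, $\min_{|z|=r}|v_+|$ is unbounded as $r\to\infty$, which gives \eqref{open}. Trigonometric polynomials are a special case.
\end{proof}

\section{Appendix}

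\begin{proof}[Proof of Lemma \ref{sub}]
On $|z|<3r$ write
$$u=H+\int\log|\cdot-w|\,d\mu(w).$$
Here $\mu$ has mass at most $Cq$, and $H$ is harmonic with $|\nabla H|\le Cq$ on $|z|\le2r$. Put $s=\zeta/(q(t-w))$. For $|t-w|\ge1/q$ we use $\log|1+s|\le\Re s+|s|^2/2$. For $|t-w|<1/q$ we use $\log|1+s|\le|\zeta|-\log(q|t-w|)$. This gives
$$u(t+\zeta/q)-u(t)\le C(1+|\zeta|^2)\big(1+|T(t)|+M_1(t)+M_2(t)\big),$$
where
\begin{gather*}
T(t)=\frac1q\int_{|t-w|\ge1/q}\frac{d\mu(w)}{t-w},\qquad M_1(t)=\frac1{q^2}\int_{|t-w|\ge1/q}\frac{d\mu(w)}{|t-w|^2},\\
M_2(t)=\int_{|t-w|<1/q}\big(1-\log(q|t-w|)\big)\,d\mu(w).
\end{gather*}
By Fubini's theorem, $M_1$ and $M_2$ have $L^1(\R)$ norms at most $C$.

Move each $w$ vertically away from the real axis by $1/q$, and remove the truncation in $T$. This changes $T$ by at most $M_1+M_2$. The resulting function is a sum of the Cauchy transforms of two positive measures of mass at most $C$, one in each open half-plane. By the weak type inequality for Herglotz functions, its modulus exceeds $\lambda$ only on a set of measure at most $C/\lambda$. The lemma follows.
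\end{proof}

\end{document}
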